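# ANTICYCLOTOMIC HEIGHTS AND SELMER MODULES; THE EFFECT OF VARYING THE CM FIELD

Claude

*Autonomous unpublished manuscript*

Let $E$ be an elliptic curve over a number field, with good ordinary reduction above an odd prime $p$. Every $\mathbb Z_p$-extension of the ground field defines a $p$-adic height pairing on the points of $E$. Suppose that this pairing is non-degenerate and that $\text{Ш}[p^\infty]$ is finite. Then, by Schneider and Perrin-Riou ([27], [24]), the Selmer module of the extension is torsion, and its characteristic series vanishes at the origin to order equal to the rank. Bertrand [4] proved a non-vanishing theorem for curves with complex multiplication. For other curves, non-degeneracy is usually assumed, or checked numerically. We obtain it in two situations by keeping $E$ and $p$ fixed and letting the field vary.

The first situation is the one with which Perrin-Riou's paper [25] ends. Take $E$ over $\mathbb Q$ and an imaginary quadratic field $K$ satisfying the Heegner hypothesis. Let $r$ be the order of vanishing of the $\Lambda$-adic Heegner class at the trivial character. She asks how the parity and the value of $r$ are related to the rank. The expected parity is equivalent to the sign conjecture of Mazur and Rubin [16], and the expected value is due to Bertolini and Darmon [3]. We prove that **if $E(\mathbb Q)$ is infinite, the sign conjecture holds for all $K$ such that the twist $E^K$ has analytic rank at most one, with at most four exceptions** (5.2.2). Under the finiteness hypothesis on Ш made in [16], it follows that the conjecture holds for 100% of the fields $K$, for every $E$ and $p$. For curves of rank two we also determine $r$. For the same curves we answer, for all but 24 of these fields, another question of [25], the existence of Heegner points of non-zero $p$-adic height, provided that the cyclotomic height on $E(\mathbb Q)$ is not identically zero (5.3.1).

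The second situation allows any rank and any ground field. Assume that Tate–Shafarevich groups are finite and that $E$ satisfies two genericity conditions. We prove that **after a finite base change there is a $\mathbb Z_p$-extension whose height pairing is non-degenerate** (3.1.1). Over the larger field, the Selmer module is then torsion and the algebraic $p$-adic Birch and Swinnerton-Dyer rank formula holds, for all $\mathbb Z_p$-extensions outside a hypersurface (4.2.1). No modularity and no $L$-function is used.

Both results rest on one observation. As in Bertrand's work, a height $\langle P,Q\rangle$ is a linear form in the logarithm of a point of a semi-abelian variety. For anticyclotomic heights, neither the variety nor the linear form depends on $K$. Points orthogonal to $P$ that come from different fields therefore lie on a single analytic subgroup, and they are independent for Galois reasons. A theorem of six exponentials type then bounds their number, although it gives nothing for one field of small rank.

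These results stop short of Schneider's conjecture on the cyclotomic height. They do not identify the exceptional fields, and they do not give the value of $r$ beyond rank two.

## Contents

1. Preliminaries from transcendence theory
2. Height pairings and a finiteness theorem
3. Construction of non-degenerate pairings
4. Consequences for Selmer modules
5. Heegner points

## 1. Preliminaries from transcendence theory

Throughout, $\overline{\mathbb Q}$ is regarded as a subfield of $\mathbb C_p$.

1.1. **Extensions by a torus.** Let $A=E_1\times\dots\times E_n$ be a product of pairwise non-isogenous elliptic curves over $\overline{\mathbb Q}$. Let $G$ be the extension of $A$ by $\mathbb G_m^s$ attached to $\mathbb Z$-linearly independent points $P_1,\dots,P_s$ of the dual of $A$. Put $d=n+s=\dim G$.

1.1.1. **Lemma.** *A connected algebraic subgroup $H\ne G$ has trivial image in at least one $E_i$.*

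*Proof.* The image of $H$ in $A$ is a product of some of the $E_i$. Suppose that it is all of $A$. Then $H\cap\mathbb G_m^s$ is a proper subgroup of $\mathbb G_m^s$, so it is killed by a non-zero character $(a_1,\dots,a_s)$. In the push-out of $G$ along this character, the image of $H$ maps isomorphically onto $A$. The push-out therefore splits, and $\sum a_iP_i=0$. This is a contradiction. □

1.2. **Algebraic points of an analytic subgroup.** The logarithm of $G$ is defined at those points of $G(\mathbb C_p)$ which have a non-zero multiple in every neighbourhood of the origin. The next statement is a $p$-adic case of Waldschmidt's theorem on analytic subgroups [30]. We give a proof by Laurent's interpolation determinants [14].

1.2.1. **Proposition.** *Let $W\subset\operatorname{Lie}G(\mathbb C_p)$ be a subspace of codimension $c$, with $0<c<d$. Let $R_1,\dots,R_\ell\in G(\overline{\mathbb Q})$ be points whose logarithms are defined and lie in $W$. If their images in each $E_i$ are linearly independent over $\mathbb Z$, then*
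$$\ell\le 2d(d-c)/c .$$

*Proof.* Put $\delta=d-c$, and assume $\ell\ge1$. By Serre [28], $G$ has a projective embedding for which the logarithmic Weil height satisfies $h(\sum a_jR_j)=O(B^2)$ when $|a_j|\le B$. We may suppose that the coordinate $X_0$ does not vanish at the origin.

Choose coordinates $w=(w_1,\dots,w_\delta)$ on $W$ such that the functions $(X_i/X_0)\circ\exp$ are power series converging on the closed unit polydisc. Let $C\ge1$ bound their coefficients. After replacing the $R_j$ by multiples, every point of the group they generate has the form $\exp(w)$ with all $|w_i|\le1/p$. Let $k$ be a number field over which the embedding and the $R_j$ are defined.

We use Philippon's zero estimate [26]. It gives a constant $c_1$ with the following property. Let $\Sigma\ni0$ be a finite subset of $G$, and suppose that some form of degree $D$ vanishes on $\Sigma+\dots+\Sigma$ ($d$ terms) without vanishing on $G$. Then $\#\big((\Sigma+H)/H\big)\le c_1D^d$ for some connected algebraic subgroup $H\neq G$.

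Take $D$ large, and put
$$B=\lceil(c_1D^d)^{1/\ell}\rceil,\qquad \Sigma=\Big\{\sum a_jR_j:\ 0\le a_j\le B\Big\}.$$
By Lemma 1.1.1, the image of $\Sigma$ modulo any such $H$ has $(B+1)^\ell>c_1D^d$ elements. Hence no such form exists.

Let $f_1,\dots,f_m$ be monomials forming a basis of the forms of degree $D$ modulo those vanishing on $G$. We have $m\asymp D^d$. By what precedes, there are points $S_1,\dots,S_m\in\Sigma+\dots+\Sigma$ such that
$$\Delta=\det\big((f_i/X_0^D)(S_j)\big)\ne0 .$$
Since $\Delta\in k$ and $h(\Delta)\le\log m!+D\sum_jh(S_j)$, the product formula gives
$$-\log|\Delta|_p\ll m(\log m+DB^2).\tag{1.2.1}$$

Now write $(f_i/X_0^D)\circ\exp=\sum_\kappa a_{i,\kappa}w^\kappa$, where $|a_{i,\kappa}|\le C^D$. By multilinearity,
$$\Delta=\sum_{\kappa_1,\dots,\kappa_m}\Big(\prod_ia_{i,\kappa_i}\Big)\det\big(w(S_j)^{\kappa_i}\big).$$
Only the terms with pairwise distinct $\kappa_i$ survive. Put $t=\lfloor(m/2)^{1/\delta}\rfloor$. At most $m/2$ multi-indices have total degree less than $t$, so each surviving term has $\sum|\kappa_i|\ge mt/2$. Therefore
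$$|\Delta|_p\le C^{mD}p^{-mt/2}.\tag{1.2.2}$$
Comparing (1.2.1) and (1.2.2) gives $D^{d/\delta}\ll D^{1+2d/\ell}$. Letting $D$ tend to infinity, we find $c/\delta\le2d/\ell$. □

## 2. Height pairings and a finiteness theorem

2.1. **Notation.** Let $F$ be a totally real field and $L/F$ an extension of degree $n$. The field $L$ is arbitrary, and $L=F$ is allowed. Let $E/L$ be an elliptic curve with good ordinary reduction at all places above $p$. The letter $\sigma$ runs over the $F$-embeddings of $L$ in $\overline{\mathbb Q}$. We assume that the curves $\sigma E$ are pairwise non-isogenous over $\overline{\mathbb Q}$. This is no condition when $L=F$.

For a number field $M$, put $Z(M)=\operatorname{Hom}_{\rm cont}(G_M,\mathbb Q_p)$. Its elements are also regarded as idele class characters. If $M\supset L$ and $\rho\in Z(M)$, let $\langle\ ,\ \rangle_\rho$ be the canonical height pairing of Mazur and Tate [18] on $E(M)$. It is symmetric, and it is linear in $\rho$, so we may allow $\rho\in Z(M)\otimes\mathbb C_p$. It is compatible with automorphisms of $M/L$. For a finite extension $M'/M$ it satisfies
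$$\langle x,y\rangle_{\rho|M'}=\langle x,\operatorname{Tr}_{M'/M}y\rangle_\rho\qquad(x\in E(M),\ y\in E(M')).\tag{2.1.1}$$

Let $K$ be a totally imaginary quadratic extension of $F$ not contained in $L$. Write $\tau$ for the non-trivial automorphism of $LK/L$, and $E(LK)^-$ for the group of points with $\tau Q=-Q$. Each $\sigma$ is extended to $LK$ by the identity on $K$.

A character $\rho\in Z(K)\otimes\mathbb C_p$ is *anticyclotomic* if $\tau$ sends it to $-\rho$. We keep the letter $\rho$ for its restriction to $LK$. For such a character, $E(L)$ and $E(LK)^-$ are both isotropic.

One anticyclotomic character will be distinguished. Let $\iota:K\otimes\mathbb Q_p\to\mathbb C_p$ be induced by the inclusion of $K$. On $(\mathcal O_K\otimes\mathbb Z_p)^\times$ consider the homomorphism
$$x\mapsto\log_p\iota(x)-\log_p\iota(\tau x).$$
It kills $\mathcal O_K^\times$, because $x/\tau x$ is a root of unity when $x$ is a unit of a CM field. Since the class group is finite, it extends uniquely to an anticyclotomic character $\nu_K\in Z(K)\otimes\mathbb C_p$. We write $\langle\ ,\ \rangle_K$ for the resulting pairing on $E(LK)$. When $F=\mathbb Q$, the character $\nu_K$ is proportional to the one defining the anticyclotomic $\mathbb Z_p$-extension of $K$.

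2.2. **The height as a linear form.** Suppose that $s=\operatorname{rank}E(L)$ is positive.

2.2.1. **Lemma.** *There are an extension $G$ of $\prod_\sigma\sigma E$ by $\mathbb G_m^s$ as in §1.1, and an injective linear map $u\mapsto\lambda_u$ from $E(L)\otimes\mathbb C_p$ to the dual of $\operatorname{Lie}G(\mathbb C_p)$, with the following property. For every $K$ and every $Q\in E(LK)^-$ there are an integer $m\ge1$ and a point $R\in G(\overline{\mathbb Q})$ above $(2m\,\sigma Q)_\sigma$ such that $\log R$ is defined and*
$$\lambda_u(\log R)=m\langle u,Q\rangle_K\qquad\text{for all }u .$$

*Proof.* Choose independent points $P_1,\dots,P_s\in E(L)$ which lie everywhere in the identity component of the Néron model $\mathcal E/\mathcal O_L$ and reduce to $0$ above $p$. Each $P_i$ defines an extension $\mathcal G_i$ of $\mathcal E$ by $\mathbb G_m$ over $\mathcal O_L$.

We recall the construction of [18]. If $\tilde Q\in\mathcal G_i(M)$ lifts $Q\in E(M)$, then
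$$\langle P_i,Q\rangle_\rho=\sum_w\psi_w(\tilde Q),$$
where $w$ runs over the finite places of $M$, and $\psi_w$ is a continuous homomorphism on $\mathcal G_i(M_w)$ extending $\rho_w$.

- If $w\nmid p$, then $\psi_w$ vanishes on an open subgroup, and hence on every compact subgroup.
- If $w$ lies above a place $v\mid p$ of $L$, then $\psi_w=\rho_w\circ\theta_{i,v}$ on the formal group. Here $\theta_{i,v}:\widehat{\mathcal G}_i\to\widehat{\mathbb G}_m$ is the retraction given by the canonical formal splitting of the Poincaré biextension. It is defined over $\mathcal O_{L,v}$, and it depends neither on $M$ nor on $\rho$.

Let $\mathcal G$ be the fibre product of the $\mathcal G_i$ over $\mathcal E$. Define $G$ as the push-out of $\prod_\sigma\sigma\mathcal G_L$ along the multiplication map $(\mathbb G_m^s)^n\to\mathbb G_m^s$. Its class consists of the independent points $(\sigma P_i)_\sigma$.

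Each $\sigma$ determines a place $v\mid p$ of $L$. The differential of $\theta_{i,v}$ gives a linear form $\lambda_{i,\sigma}$ on the Lie algebra of $\sigma\mathcal G_L$, equal to the $i$-th coordinate on the torus. The sum $\lambda_i=\sum_\sigma\lambda_{i,\sigma}$ therefore factors through $\operatorname{Lie}G$, and the $\lambda_i$ are linearly independent. For $u=\sum u_iP_i$ put $\lambda_u=\sum u_i\lambda_i$.

Now let $Q\in E(LK)^-$. Some multiple of $Q$ lies in $\mathcal E(\mathcal O_{LK})$. The obstruction to lifting it to $\mathcal G(\mathcal O_{LK})$ lies in the finite group $\operatorname{Pic}(\mathcal O_{LK})^s$. Hence some multiple $mQ$ has a lift $\tilde Q\in\mathcal G(\mathcal O_{LK})$. Enlarging $m$, we may assume that $\tilde Q$ reduces to the origin at every place above $p$.

For this lift the places prime to $p$ contribute nothing. On $(\mathcal O_{LK}\otimes\mathbb Z_p)^\times$, the character $\nu_K\circ N_{LK/K}$ is
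$$x\mapsto\sum_\sigma(\log_p\sigma x-\log_p\sigma\tau x).$$
Since the $\theta_{i,v}$ are defined over the completions of $L$, we obtain
$$m\langle P_i,Q\rangle_K=\sum_\sigma\lambda_{i,\sigma}\big(\log\sigma(\tilde Q-\tau\tilde Q)\big).$$
Take for $R$ the image in $G$ of $\big(\sigma(\tilde Q-\tau\tilde Q)\big)_\sigma$. □

2.3. **Varying the field.** For a subspace $Y\subset E(L)\otimes\mathbb C_p$, let $m_K(Y)$ be the rank of the group
$$\{Q\in E(LK)^-:\ \langle Y,Q\rangle_K=0\}.$$

2.3.1. **Theorem.** *Let $Y$ have dimension $c\ge1$. Let $K$ run over any family for which the fields $LK$ are pairwise distinct. Then*
$$\sum_Km_K(Y)\le\frac{2(n+s)(n+s-c)}{c}.$$

*Proof.* We may assume that the family is finite. For each $K$, choose $m_K(Y)$ independent points of $E(LK)^-$ orthogonal to $Y$. Lemma 2.2.1 attaches points $R_j\in G(\overline{\mathbb Q})$ to them. All their logarithms lie in $W=\bigcap_{u\in Y}\ker\lambda_u$, which has codimension $c$.

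Fix $\sigma$. The images in $\sigma E$ of points coming from different fields lie in the eigenspaces of different quadratic characters of $G_{\sigma L}$. So the images of all the $R_j$ in $\sigma E$ are independent, and Proposition 1.2.1 applies. □

2.3.2. **Corollary.** *Let $E/\mathbb Q$ have rank $s\ge1$, and let $K$ run over all imaginary quadratic fields.*

*1) Call $K$ exceptional if $E(K)^-$ is infinite and orthogonal to $E(\mathbb Q)$. There are at most $2+2/s\le4$ exceptional fields.*

*2) Given $u\neq0$ in $E(\mathbb Q)\otimes\mathbb Q_p$, there are at most $2s(s+1)$ fields $K$ for which some point of infinite order of $E(K)^-$ is orthogonal to $u$.*

These are the cases $c=s$ and $c=1$ of the theorem, with $n=1$.

2.3.3. **Remark.** Exceptional fields exist. Suppose that $E$ has rank one and complex multiplication by $K=\mathbb Q(\sqrt D)$. The endomorphism $\sqrt D$ is anti-self-adjoint and the pairing is symmetric, so $\langle P,\sqrt D\,P\rangle_K=0$.

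## 3. Construction of non-degenerate pairings

3.1. **Hypotheses and statement.** Let $F$, $L$ and $E$ be as in §2.1, and let $\tilde L$ be the Galois closure of $L/F$.

Call a finite place $\mathfrak q$ of $F$ *special* if there is a place $\mathfrak Q\mid\mathfrak q$ of $L$ such that $L_{\mathfrak Q}=F_{\mathfrak q}$, the curve $E$ has multiplicative reduction at $\mathfrak Q$, and $E$ has good reduction at the other places above $\mathfrak q$. We consider the following hypotheses.

(Gal) The fields $\tilde L(\sigma E[2])$ together generate an extension of $\tilde L$ with Galois group $S_3^{\,n}$.

(Mult) There is a special place.

(Fin) For every totally real $F'\supset F$, the quadratic twists of $E$ over $LF'$ have finite $\text{Ш}[2^\infty]$.

When $L=F$, the first two say that the representation on $E[2]$ is surjective and that $E$ has a place of multiplicative reduction.

Hypothesis (Mult) implies that the $\sigma E$ are pairwise non-isogenous. Indeed, each of them is the only one with non-integral $j$-invariant at a suitable place of $\overline{\mathbb Q}$ above $\mathfrak q$.

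3.1.1. **Theorem.** *Assume* (Gal), (Mult) *and* (Fin). *There are a CM field $K\supset F$ and a non-zero anticyclotomic character $\rho\in Z(K)$ such that $\langle\ ,\ \rangle_\rho$ is non-degenerate on $E(LK)\otimes\mathbb Q_p$.*

We shall enlarge $F$ by successive quadratic extensions, each of which adds exactly one independent point. Theorem 2.3.1 lets us choose that point so that the rank of the pairing increases.

3.2. **Twisting two curves at once.** For a quadratic twist $A$ of $E$ over $L$, let $\operatorname{Sel}(A)\subset H^1(L,E[2])$ be its 2-Selmer group, and let $d(A)$ be its dimension. Characters of $F$ are restricted to $L$ without change of notation. The following lemma adapts the method of Mazur and Rubin [17].

3.2.1. **Lemma.** *Assume* (Gal). *Let $A_1,A_2$ be quadratic twists of $E$, and let $\Sigma$ be a finite set of places of $F$. There are infinitely many quadratic characters $\chi$ of $F$, trivial at all places of $\Sigma$, such that*
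$$d(A_i^\chi)\le1\quad\text{and}\quad d(A_i^\chi)\equiv d(A_i)\pmod 2\qquad(i=1,2).$$

*Proof.* We construct a character $\chi$, trivial at $\Sigma$ and ramified somewhere, such that $d(A_i^\chi)=d(A_i)-2$ if $d(A_i)\ge2$, and $d(A_i^\chi)=d(A_i)$ otherwise. The lemma follows by iterating, adding the ramified primes to $\Sigma$ each time. We may assume that $\Sigma$ contains the infinite places, the places above $2$, and the places below those where $A_1$ or $A_2$ has bad reduction.

*Comparison of Selmer groups.* Let $A$ be one of the $A_i$. Let $\mathcal T$ be a finite set of places $w$ of $L$, not above $\Sigma$, with $\dim A(L_w)[2]=1$. Write $\operatorname{Sel}_{\mathcal T}(A)\subset\operatorname{Sel}(A)\subset\operatorname{Sel}^{\mathcal T}(A)$ for the groups with, respectively, the zero condition and no condition at $\mathcal T$. Global duality gives

(a) $\dim\operatorname{Sel}^{\mathcal T}(A)-\dim\operatorname{Sel}_{\mathcal T}(A)=\#\mathcal T$.

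Suppose that $\chi$ is trivial at $\Sigma$, and that $\mathcal T$ is the set of places of $L$ where $\chi$ ramifies and $A(L_w)[2]\ne0$. Then:

(b) $\operatorname{Sel}_{\mathcal T}(A)\subset\operatorname{Sel}(A^\chi)\subset\operatorname{Sel}^{\mathcal T}(A)$, and at each place of $\mathcal T$ the local conditions for $A$ and $A^\chi$ have zero intersection;

(c) $d(A^\chi)\equiv d(A)+\#\mathcal T\pmod2$.

For these facts see [17, Theorem 2.7 and Lemmas 2.10, 2.11, 3.2]. The congruence is due to Kramer.

*A supply of primes.* Choose a modulus $\mathfrak m$ supported on $\Sigma$ such that totally positive elements congruent to $1$ modulo $\mathfrak m$ are squares at every place of $\Sigma$. Let $\Omega$ be the compositum of the narrow ray class field of $F$ modulo $\mathfrak m$ with all the fields $\tilde L(\sigma E[2])$.

By (Gal), the commutator subgroup of $\operatorname{Gal}(\Omega/\tilde L)$ is $(\mathbb Z/3)^n$. The factor belonging to $E$ is normal in $\operatorname{Gal}(\Omega/L)$ and fixes no non-zero element of $E[2]$. Hence $H^1(\Omega/L,E[2])=0$. Since $E[2]$ is irreducible, every non-zero class in $H^1(L,E[2])$ restricts to a surjection $G_\Omega\to E[2]$.

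Let $g\in G_{\tilde L}$ act with order $2$ on $E[2]$ and with order $3$ on the other $\sigma E[2]$. Let $c_1,c_2$ be non-zero classes, possibly equal. Applying the preceding surjectivity to $c_1$, $c_2$ and, if it is non-zero, $c_1+c_2$, we find $h\in G_\Omega$ such that
$$c_i(hg)=c_i(h)+c_i(g)\notin(g-1)E[2]\qquad(i=1,2).$$
Chebotarev's theorem now gives infinitely many primes $\mathfrak l$ of $F$ with these properties:

- the Frobenius of $\mathfrak l$ in $\Omega$ is conjugate to $g$;
- exactly one place $w\mid\mathfrak l$ of $L$ has $E(L_w)[2]\ne0$, and this group has dimension $1$;
- $c_1$ and $c_2$ are non-zero at $w$.

The same holds with $g^{-1}$ in place of $g$.

*Choice of $\chi$.* Using $g$, choose $(\mathfrak l_1,w_1)$ so that each non-zero $\operatorname{Sel}(A_i)$ has non-zero localization at $w_1$. Then define classes $c_i'$ as follows.

- If $d(A_i)\ge2$, let $c_i'$ be a non-zero class of $\operatorname{Sel}(A_i)$ vanishing at $w_1$.
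- If $d(A_i)=0$, let $c_i'$ be the non-zero class of $\operatorname{Sel}^{\{w_1\}}(A_i)$ given by (a).

Using $g^{-1}$, choose $(\mathfrak l_2,w_2)$ with $\mathfrak l_2\ne\mathfrak l_1$, so that the classes $c_i'$ just defined are non-zero at $w_2$. The ideal $\mathfrak l_1\mathfrak l_2$ has a totally positive generator $x\equiv1\bmod\mathfrak m$. Let $\chi$ be the character of $F(\sqrt x)$. It is trivial at $\Sigma$, and $\mathcal T=\{w_1,w_2\}$.

If $d(A_i)\ge2$, then $\operatorname{Sel}_{\mathcal T}(A_i)$ has dimension $d(A_i)-2$. By (a), $\operatorname{Sel}^{\mathcal T}(A_i)=\operatorname{Sel}(A_i)$. By (b), $\operatorname{Sel}(A_i^\chi)=\operatorname{Sel}_{\mathcal T}(A_i)$.

If $d(A_i)\le1$, then $\operatorname{Sel}_{\mathcal T}(A_i)=0$, and $\operatorname{Sel}^{\mathcal T}(A_i)$ has dimension $2$. For $d(A_i)=1$, (c) gives $d(A_i^\chi)=1$. For $d(A_i)=0$, (b) excludes $c_i'$ from $\operatorname{Sel}(A_i^\chi)$, and (c) gives $d(A_i^\chi)=0$. □

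3.3. **Adjusting the parities.**

3.3.1. **Lemma.** *Assume* (Gal).

*1) If $F$ has five special places, it has a CM quadratic extension $K$, inert at four of them, such that $E(LK)^-$ is finite.*

*2) Let $K/F$ be a CM quadratic extension with character $\eta$, inert at four special places $\mathfrak q_1,\dots,\mathfrak q_4$. There are infinitely many quadratic characters $\chi$ of $F$, trivial at the infinite places and at $\mathfrak q_3,\mathfrak q_4$, such that $d(E^\chi)=0$ and $d(E^{\chi\eta})=1$.*

*Proof.* By Lemma 3.2.1, it is enough to obtain the right parities with the right local conditions.

Since $E(L)[2]=0$, the integer $d(E^\psi)$ has the parity of the $2^\infty$-Selmer corank of $E^\psi$. The 2-parity conjecture holds for $E$ over every quadratic extension of $L$ ([12], [10]). Hence $(-1)^{d(E^\psi)}w(E^\psi)$ is independent of the quadratic character $\psi$, where $w$ denotes the root number. It therefore suffices to show that the root numbers can be prescribed arbitrarily.

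Write
$$w(E^\psi)=\prod_ve_v(\psi),\qquad e_v(\psi)=w_v(E^\psi)\,\psi_v(-1).$$
At a finite place of good reduction for $E$ we have $e_v=1$. At a place of multiplicative reduction, $e_v(\psi)=-1$ exactly when $E^\psi$ is split multiplicative. Let $\Sigma_0$ consist of the infinite places of $F$ and the places below the bad places of $E$. The components of a quadratic character at $\Sigma_0$ can be chosen freely.

For 1), take $\eta$ non-trivial at infinity, and unramified non-trivial at four special places. Fix its other components on $\Sigma_0$, except at the fifth special place. The last component can be chosen to give either root number.

For 2), take $\chi$ trivial on $\Sigma_0\setminus\{\mathfrak q_1,\mathfrak q_2\}$. At the multiplicative place above $\mathfrak q_1$ or $\mathfrak q_2$, consider the pair $(e(\chi),e(\chi\eta))$. The two unramified local characters give $(-1,1)$ and $(1,-1)$, and a ramified one gives $(1,1)$. Products of two such pairs give all four possibilities. □

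3.4. **The tower.** Say that a CM quadratic extension $K/F$ is *admissible* if (Gal) holds, four special places are inert in $K$, and some anticyclotomic $\rho\in Z(K)\otimes\mathbb C_p$ gives a pairing $E(L)\times E(LK)^-\to\mathbb C_p$ of rank $b=\operatorname{rank}E(LK)^-$. Put $a=\operatorname{rank}E(L)$, so that $b\le a$.

3.4.1. **Proposition.** *Assume* (Fin). *If $K/F$ is admissible and $b<a$, there is a totally real quadratic extension $F'/F$ such that $KF'/F'$ is admissible for $E/LF'$, with ranks $a'=a$ and $b'=b+1$.*

*Proof.* Choose $u\ne0$ in $E(L)\otimes\mathbb C_p$ orthogonal to $E(LK)^-$ for $\rho$. Let $\chi$ run over the characters of Lemma 3.3.1(2), and let $K_\chi$ be the CM extension of $F$ with character $\chi\eta$. It is inert at $\mathfrak q_3$, so it is not contained in $L$.

The group $E^\chi(L)$ is finite. By (Fin) and the alternating pairing of Cassels, $\text{Ш}(E^{\chi\eta})[2]$ has even dimension. Hence $E(LK_\chi)^-$ has rank one. Let $Q_\chi$ be a point of infinite order in it.

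The map $\chi\mapsto LK_\chi$ has finite fibres. By Theorem 2.3.1, we therefore have
$$\langle u,Q_\chi\rangle_{K_\chi}\ne0$$
for all but finitely many $\chi$. Choose such a $\chi$ whose field $F'$ is not contained in the compositum of the $\tilde L(\sigma E[2])$. Put $K'=KF'$ and $L'=LF'$.

Hypothesis (Gal) still holds. The four places of $F'$ above $\mathfrak q_3,\mathfrak q_4$ are special and inert in $K'$. Moreover
$$E(L')\otimes\mathbb Q=E(L)\otimes\mathbb Q,\qquad E(L'K')^-\otimes\mathbb Q=\big(E(LK)^-\otimes\mathbb Q\big)\oplus\mathbb Q\,Q_\chi .$$

The field $K'$ contains both $K$ and $K_\chi$, and the character
$$\rho'=\rho|_{K'}+\nu_{K_\chi}|_{K'}$$
is anticyclotomic. Points of $E(LK)^-$ have trace zero to $LK_\chi$, and $Q_\chi$ has trace zero to $LK$. So (2.1.1) gives, for $x\in E(L)$ and $y\in E(LK)^-$,
$$\langle x,y\rangle_{\rho'}=2\langle x,y\rangle_\rho,\qquad\langle x,Q_\chi\rangle_{\rho'}=2\langle x,Q_\chi\rangle_{K_\chi}.$$
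The $b$ independent linear forms in $x$ given by the first formula vanish at $u$. The form given by the second does not. The new pairing thus has rank $b+1$. □

*Proof of Theorem 3.1.1.* Replace $F$ by a totally real multiquadratic extension of degree $8$ in which a special place splits completely, and which is linearly disjoint from the field in (Gal). Replace $L$ by its compositum with this extension.

Lemma 3.3.1(1) gives an admissible extension with $b=0$. Apply Proposition 3.4.1 until $b=a$. The pairing on the whole Mordell–Weil group then has matrix
$$\begin{pmatrix}0&B\\ {}^tB&0\end{pmatrix}$$
with $B$ invertible. Finally, $\det B$ is a polynomial in $\rho$ which does not vanish identically on the anticyclotomic characters with values in $\mathbb C_p$. It is therefore non-zero at some non-zero one with values in $\mathbb Q_p$. □

## 4. Consequences for Selmer modules

4.1. **Heights and descent.** Let $E$ be defined over a number field $M$, with good ordinary reduction above $p$. Let $S$ be the compact $p$-adic Selmer group of $E/M$ tensored with $\mathbb Q_p$. It contains $E(M)\otimes\mathbb Q_p$, with equality when $\text{Ш}(E/M)[p^\infty]$ is finite.

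A non-zero $\rho\in Z(M)$ cuts out a $\mathbb Z_p$-extension $M_\rho$, with Iwasawa algebra $\Lambda=\mathbb Z_p[[T]]$. Let $X(\rho)$ be the Pontryagin dual of the $p^\infty$-Selmer group over $M_\rho$. Let $\check S(\rho)$ be the inverse limit of the compact Selmer groups of the layers. Put $\mathcal O=\Lambda_{(T)}$, a discrete valuation ring with residue field $\mathbb Q_p$, and write
$$X(\rho)\otimes\mathcal O\simeq\mathcal O^{e}\oplus\bigoplus_{i\ge1}(\mathcal O/T^i)^{e_i}.$$

We use the following known facts. They come from Mazur's control theorem and from the description of the height as a Bockstein map ([24], [20, Chapter 11]; see also [27], [2], [11]).

4.1.1. **Proposition.** *1) We have $\dim S=e+\sum_ie_i$.*

*2) The pairing $\langle\ ,\ \rangle_\rho$ extends to a symmetric pairing on $S$, linear in $\rho$ and compatible with field automorphisms. Its rank is $e_1$.*

*3) The module $\check S(\rho)\otimes\mathcal O$ is free of rank $e$, and its quotient by $T$ injects into $S$. The image, which is the space of universal norms, lies in the kernel of the pairing.*

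4.2. **The order of vanishing.**

4.2.1. **Theorem.** *Keep the hypotheses of Theorem 3.1.1, let $M=LK$ be the field it provides, and suppose that $\text{Ш}(E/M)[p^\infty]$ is finite. There is a non-zero homogeneous polynomial on $Z(M)$ such that, for every non-zero $\rho$ at which it does not vanish:*

*1) $X(\rho)$ is a torsion $\Lambda$-module, and the rank of $E$ is bounded in $M_\rho$;*

*2) the characteristic series of $X(\rho)$ vanishes at $T=0$ to order exactly $\operatorname{rank}E(M)$.*

*Proof.* Take the discriminant of $\langle\ ,\ \rangle_\rho$ on $S=E(M)\otimes\mathbb Q_p$. It is a non-zero polynomial by Theorem 3.1.1. Where it does not vanish we have $e_1=\dim S$. Hence $e=0$, and $e_i=0$ for $i\ge2$. □

For curves of analytic rank one over $\mathbb Q$, no hypothesis on Ш is needed.

4.2.2. **Theorem.** *Let $E/\mathbb Q$ have analytic rank one. With at most four exceptions, every imaginary quadratic field $K$ for which $E^K$ has analytic rank one has the following property. The anticyclotomic height on $E(K)$ is non-degenerate, and the anticyclotomic Selmer module is torsion, with a characteristic series vanishing to order exactly $2$.*

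*Proof.* By the theorems of Gross–Zagier and Kolyvagin, $S=E(K)\otimes\mathbb Q_p$, and each eigenspace of $\tau$ is a line. Apply Corollary 2.3.2(1) and Proposition 4.1.1. □

## 5. Heegner points

5.1. **Preliminaries.** Let $E/\mathbb Q$ have conductor $N$, root number $\epsilon$, and good ordinary reduction at $p$. Call an imaginary quadratic field $K$ a *Heegner field* if its discriminant is less than $-4$ and prime to $Np$, and all primes dividing $N$ split in it.

Let $X$ and $\check S$ be the modules of §4.1 for the anticyclotomic $\mathbb Z_p$-extension $D_\infty=\bigcup D_n$ of $K$. Let $S^\pm$ be the eigenspaces of $\tau$ on $S$, of dimensions $s^\pm$. By Nekovář's parity theorem [19], $(-1)^{s^\pm}=\pm\epsilon$.

Heegner points of $p$-power conductor, stabilized by the unit root of Frobenius, give an element $z=(z_n)$ of $\check S$. By Cornut and Vatsal ([8], [9]), $z\ne0$. Kolyvagin's method then shows that $X$ has rank one ([21]; see [25, §5.5]). So the universal norms form a line $U_K\subset S$.

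In $\check S\otimes\mathcal O$ write $z=T^rz'$ with $r$ maximal. The image $z'_0$ of $z'$ in $S$ spans $U_K$. This is the derived class of [25, §5.6.2], and by [25, Lemme 5.6.7] it satisfies $\tau z'_0=-(-1)^r\epsilon\,z'_0$. Hence, for either sign,
$$U_K\subset S^\pm\iff r\equiv s^\pm-1\pmod2 .\tag{5.1.1}$$

The sign conjecture [16, Conjecture 5] says that $U_K$ lies in the eigenspace of larger dimension. It is stated there assuming Ш finite; we use Selmer ranks in general. The conjecture of Bertolini and Darmon [3] predicts that $r=\max(s^+,s^-)-1$. The sign conjecture is trivial when $s^+$ or $s^-$ is zero.

5.2. **The sign.**

5.2.1. **Theorem.** *Suppose that $E(\mathbb Q)$ is infinite. Let $K$ be a Heegner field with $E^K(\mathbb Q)$ infinite and $\min(s^+,s^-)=1$. Unless $K$ is one of the at most four exceptional fields, the sign conjecture holds for $K$, and*
$$r\equiv\max(s^+,s^-)-1\pmod2 .$$

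*Proof.* The smaller eigenspace is spanned by a point of $E(K)$. Since $K$ is not exceptional, this point is not in the kernel of the height. The line $U_K$ is stable under $\tau$ and lies in the kernel, so it is contained in the other eigenspace. Now use (5.1.1). □

5.2.2. **Corollary.** *1) If $E(\mathbb Q)$ is infinite, the sign conjecture holds for all but at most four of the Heegner fields for which $E^K$ has analytic rank at most one.*

*2) Let $E$ be arbitrary, and suppose that $E$ and its quadratic twists have finite $\text{Ш}[p^\infty]$. Then the sign conjecture holds for 100% of Heegner fields, ordered by discriminant. If $E$ has rank one, it holds for all Heegner fields but at most two.*

*Proof.* 1) By Gross–Zagier and Kolyvagin, either $s^-=0$, or $s^-=1$ and $E^K(\mathbb Q)$ is infinite.

2) Here $s^\pm$ are the Mordell–Weil ranks. By Smith [29], 100% of the quadratic twists of $E$ have $2^\infty$-Selmer corank at most one, and hence rank at most one. Heegner fields have positive density, so $s^-\le1$ for 100% of them. For these, the conjecture is either trivial or covered by the theorem.

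If $s^+=1$, then $s^-$ is even. Each exceptional Heegner field then contributes at least $2$ to the sum in Theorem 2.3.1, which is at most $4$. □

5.3. **Curves of rank two.** Suppose that $E(\mathbb Q)$ has rank two and that $\text{Ш}(E/\mathbb Q)[p^\infty]$ is finite. Let $\mathcal K$ be the set of Heegner fields for which $E^K$ has analytic rank one. It is infinite ([5], [6]).

Let $\kappa$ be the logarithm of the cyclotomic character. The cyclotomic heights over the fields $D_n$ combine into a sesquilinear pairing $\langle\!\langle\ ,\ \rangle\!\rangle$ on $\check S$ with values in $\Lambda\otimes\mathbb Q$ ([23], [25, §5.6]). At a character $\varphi$ of $\operatorname{Gal}(D_n/K)$, the value of $\langle\!\langle x,y\rangle\!\rangle$ is a non-zero multiple of
$$\sum_g\varphi(g)\langle g\,x_n,y_n\rangle_\kappa .$$

5.3.1. **Theorem.** *1) For all but at most three $K\in\mathcal K$, the line $U_K$ is the orthogonal of $E(K)^-$ in $E(\mathbb Q)\otimes\mathbb Q_p$, and*
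$$X\otimes\mathcal O\simeq\mathcal O\oplus(\mathcal O/T)^2 .$$
*If moreover $p>3$ splits in $K$, the discriminant of $K$ is odd and $E[p]$ is irreducible, then $r=1$.*

*2) A given line of $E(\mathbb Q)\otimes\mathbb Q_p$ equals $U_K$ for at most twelve $K\in\mathcal K$. In particular, infinitely many lines occur, and $E(\mathbb Q)\otimes\mathbb Q_p$ is spanned by derived Heegner classes.*

*3) Suppose that the cyclotomic height on $E(\mathbb Q)$ is not identically zero. For all but at most $24$ fields $K\in\mathcal K$ we have $\langle\!\langle z,z\rangle\!\rangle\ne0$. For these fields, the $\varphi$-component of the Heegner class has non-zero cyclotomic height for all but finitely many characters $\varphi$ of finite order. Moreover, apart from $D_\infty$, at most two $\mathbb Z_p$-extensions of $K$ have a Selmer module which is not torsion.*

*Proof.* For $K\in\mathcal K$ we have $S^+=E(\mathbb Q)\otimes\mathbb Q_p$, and $S^-$ is spanned by a point $Q_K\in E(K)^-$.

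1) By Corollary 2.3.2(1) there are at most three exceptional fields. For the others, the anticyclotomic height has rank $2$ on the three-dimensional space $S$. Its kernel is the orthogonal of $Q_K$ in $S^+$. Since $e=1$, Proposition 4.1.1 gives the first two assertions.

Under the additional hypotheses, Perrin-Riou's Heegner point main conjecture holds after inverting $p$, by Burungale, Castella and Skinner [7]. That is, the characteristic ideal of the torsion submodule of $X$ is the square of that of $\check S/\Lambda z$ in $\Lambda\otimes\mathbb Q$. Localizing at $T$ gives $2=2r$.

2) If $U_K$ is the given line, this line is orthogonal to $Q_K$. Apply Corollary 2.3.2(2) with $s=2$.

3) A non-zero quadratic form on a plane has at most two isotropic lines. Each is orthogonal to $Q_K$ for at most twelve fields, and these include the exceptional ones. If there is no isotropic line, only the exceptional fields need be removed. So, outside at most $24$ fields, $U_K$ is a line of $S^+$ which is not isotropic for $\kappa$.

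The value of $\langle\!\langle z',z'\rangle\!\rangle$ at $T=0$ is then non-zero. Hence $\langle\!\langle z,z\rangle\!\rangle\ne0$, and by Weierstrass preparation this element has finitely many zeros.

For the last assertion, choose a basis of $S^+$, and let $H$ be the matrix of the cyclotomic height on it. Let $\nu\in Z(K)$ be a non-zero anticyclotomic character. Let $(v_1,v_2)$ be the $\nu$-heights of the basis vectors against $Q_K$. Then $u=(v_2,-v_1)$ spans $U_K$. Since $S^+$ and $S^-$ are orthogonal for $\kappa$, the discriminant of the height attached to $x\kappa+y\nu$ is
$$x\,\big(x^2\langle Q_K,Q_K\rangle_\kappa\det H-y^2\langle u,u\rangle_\kappa\big).$$
As $\langle u,u\rangle_\kappa\ne0$, it vanishes on at most two lines other than $x=0$. On every other line, Proposition 4.1.1 gives $e=0$. □

5.4. **Further remarks.** The lines $U_K$ are the shadow lines, whose distribution is studied numerically in [1]. Theorem 5.3.1 shows that the anticyclotomic height determines them for all but three fields, and that each is repeated only boundedly often. The last assertion of the theorem is Mazur's growth number conjecture ([15, §18]; see [13]) for these curves and fields, up to two undecided $\mathbb Z_p$-extensions.

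A proof of Goldfeld's conjecture has been announced in [22]. We have not used it. If it is granted, the fields in Corollary 5.2.2(1) and in §5.3 have density one among Heegner fields, with no hypothesis on the Tate–Shafarevich groups of the twists.

When $|s^+-s^-|\ge3$, the value of $r$ depends on the second derived height of [2]. We know no expression for that pairing as a linear form in logarithms, so the method gives only the parity of $r$ in that case.
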